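\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\diam}{diam}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\eps}{\varepsilon}

\title{The Morse Local-to-Global Property for $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\Out(F_n)$ is Morse local-to-global, and that for $n\geq3$ the graph of maximally cyclic splittings is a Morse detectability space for it. This answers two questions of Russell, Spriano, and Tran. We follow the maximization strategy used for hierarchically hyperbolic groups and graph products, with sphere surgery in place of the missing hierarchy. The argument also describes all Morse subsets of $\Out(F_n)$: each one is coarsely dense or stable. In particular, Morse subgroups of infinite index are stable.
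\end{abstract}

\maketitle

\section{Introduction}

In a hyperbolic space, every quasi-geodesic is Morse, and one can test whether a path is a quasi-geodesic by looking at its subpaths of a fixed length. Many groups that are not hyperbolic still contain some Morse quasi-geodesics, and one would like to recognize these by a local test too. Russell, Spriano, and Tran \cite{RST22} call a space \emph{Morse local-to-global} when this is possible.

Hierarchically hyperbolic groups and CAT(0) groups have this property \cite{RST22}, as do graph products of infinite groups that have it \cite{Per26}. It brings with it a large part of the theory of hyperbolic groups, including:
\begin{itemize}
\item combination theorems for stable subgroups \cite[Theorem 3.1]{RST22};
\item regular languages of Morse geodesics \cite[Theorem 3.2]{CRSZ22};
\item strong $\sigma$-compactness of the Morse boundary \cite[Theorem 4.3]{HSZ24}.
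\end{itemize}
Russell, Spriano, and Tran asked whether outer automorphism groups of free groups are Morse local-to-global \cite[Question 2]{RST22}. We show that they are, so all of the above applies to them.

\begin{thm}\label{intro mltg}
For every $n$, the group $\Out(F_n)$ is Morse local-to-global.
\end{thm}

The standard route to such a result is to find a \emph{Morse detectability space}: a hyperbolic space in which the Morse quasi-geodesics, and no others, remain quasi-geodesic. Whether $\Out(F_n)$ has one is asked in \cite[Question 4.22]{RST22}. Let $\cZ$ be the graph of one-edge splittings of $F_n$ over trivial or maximal cyclic subgroups.

\begin{thm}\label{intro detect}
Let $n\geq3$. A quasi-geodesic in $\Out(F_n)$ is Morse if and only if its image in $\cZ$ under an orbit map is a quasi-geodesic, and the constants on each side determine those on the other. Thus $\Out(F_n)$ is Morse detectable.
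\end{thm}

The same question is asked there for Outer space, which we do not consider. Our proof of the forward implication applies to arbitrary Morse subsets, and gives the following dichotomy.

\begin{thm}\label{intro dichotomy}
Let $n\geq3$. A Morse subset of $\Out(F_n)$ is either coarsely dense, or it is stable and quasi-isometrically embedded in $\cZ$. In both cases the constants depend only on the Morse gauge.
\end{thm}

\begin{cor}\label{intro subgroups}
Let $n\geq3$. Every Morse subgroup of infinite index in $\Out(F_n)$ is stable, and in particular hyperbolic.
\end{cor}

The plan of the proof comes from the \emph{maximization} procedure of Abbott, Behrstock, and Durham \cite{ABD21}, as extended by Perlmutter \cite{Per26}. One cones off all product regions, shows that a Morse set cannot spend long in any of them, and concludes that it embeds in the resulting top level space. A point of \cite{Per26} is that nothing needs to be known about the geometry of the factors of these regions. This matters here, because the stabilizer of a free splitting involves $\operatorname{Aut}(F_{n-1})$. Our product regions come from these stabilizers and from Dehn twists, and the top level space is $\cZ$.

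The proofs in \cite{ABD21,Per26} rest on hierarchy paths and a distance formula. Neither is available for $\Out(F_n)$, whose Dehn function is exponential \cite{HV96,HM13b}. We use instead the fact, going back to Hatcher and Vogtmann \cite{HV96}, that sphere surgery deforms a path in $\Out(F_n)$ without making it longer. The deformation may take an enormous number of steps. Our main new tool, Lemma \ref{tether}, says that a path running along a Morse set stays tied to it however many steps are taken, provided its endpoints move only a bounded distance in the sphere graph.

The closest earlier results on $\Out(F_n)$ concern the free factor graph. Algom-Kfir \cite{AK11} showed that fully irreducible elements are Morse. Dowdall and Taylor \cite{DT18} and Hamenst\"adt and Hensel \cite{HH18} related progress in the free factor graph to stability in Outer space, and Aougab, Durham, and Taylor \cite{ADT17} deduced that convex cocompact subgroups are stable in $\Out(F_n)$. For the word metric, these results give sufficient conditions for being Morse, whereas Theorem \ref{intro mltg} needs a condition that is also necessary. Gupta and Wigglesworth \cite{GW} identified the loxodromic elements of $\cZ$. The analogs of Corollary \ref{intro subgroups} and Theorem \ref{intro dichotomy} for mapping class groups are due to Kim \cite{Kim19} and to Russell, Spriano, and Tran \cite{RST23}.

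\subsection*{Outline}
Section \ref{sec background} collects definitions and the results we quote. Section \ref{sec surgery} develops surgery for many spheres at once, describes the product regions, and proves a chain condition for stabilizers. Section \ref{sec forward} shows that a Morse subset which is not coarsely dense embeds in the sphere graph, and then in $\cZ$. Section \ref{sec converse} proves that progress in $\cZ$ implies the Morse property. Section \ref{sec mltg} deduces the results above.

\section{Background}\label{sec background}

\subsection{Morse Subsets and the Morse Local-to-Global Property}

Edges of graphs have length one, paths are edge paths, and $|p|$ is the length of a path $p$. Subsets are sets of vertices, and $\cN_r(A)$ is the set of vertices at distance at most $r$ from $A$.

\begin{definition}
A \emph{Morse gauge} is a function $M\colon[1,\infty)\times[0,\infty)\to[0,\infty)$. A nonempty subset $A$ is \emph{$M$-Morse} if every $(k,c)$-quasi-geodesic with endpoints in $A$ stays within $M(k,c)$ of $A$. A quasi-geodesic is Morse if its image is. A Morse subset is \emph{stable} if the geodesics joining its points are uniformly Morse.
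\end{definition}

The definition of a Morse quasi-geodesic in \cite{RST22} also controls subpaths. It agrees with ours up to a controlled change of gauge \cite[Lemma 2.4]{RST22}.

\begin{definition}
A space is \emph{Morse local-to-global} if for all $M,\lambda,\eps$ there are $L,M',\lambda',\eps'$ such that a map from an interval is an $M'$-Morse $(\lambda',\eps')$-quasi-geodesic whenever its restrictions to subintervals of length at most $L$ are $M$-Morse $(\lambda,\eps)$-quasi-geodesics.

A space is \emph{Morse detectable} if it has a coarsely Lipschitz map $\pi$ to a hyperbolic space such that a $(\lambda,\eps)$-quasi-geodesic $\gamma$ is Morse exactly when $\pi\circ\gamma$ is a quasi-geodesic. The gauge of $\gamma$ and the constants of $\pi\circ\gamma$ must each be bounded in terms of the other and of $\lambda,\eps$.
\end{definition}

\begin{thm}[{\cite[Theorem 4.18]{RST22}}]\label{detect implies mltg}
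Morse detectable spaces are Morse local-to-global.
\end{thm}

We will use the Morse property through nearest point projections.

\begin{notation}
Given a subset $A$ of a graph, fix for each vertex $z$ a nearest point $Pz\in A$, and put
$$\ell(z,z')=d(z,z')+d(z,A)+d(z',A).$$
Note that $d(Pz,Pz')\leq\ell(z,z')$.
\end{notation}

\begin{lemma}\label{far paths}
For every gauge $M$ and $\eps>0$ there is an integer $r=r(M,\eps)\geq1$ with the following property. Let $A$ be $M$-Morse, and let $p$ be a path from $z$ to $z'$ whose vertices are all at distance at least $r$ from $A$. Then
$$d(Pz,Pz')\leq\eps\big(|p|+d(z,A)+d(z',A)\big).$$
If $\eps\leq1/4$ and $p$ is a geodesic, then $|p|\leq2\big(d(z,A)+d(z',A)\big)$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.4]{ACGH17} there is a sublinear function $\theta$, depending only on $M$, such that $d(Pw,Pw')\leq\theta(d(w,A))$ whenever $d(w,w')\leq d(w,A)$. Choose $r$ so that $\theta(s)\leq\eps s$ for $s\geq r$. Put $w_0=z$, and obtain $w_{i+1}$ by moving a length $d(w_i,A)$ along $p$ from $w_i$, stopping on reaching $z'$. Then $d(Pw_i,Pw_{i+1})\leq\eps\, d(w_i,A)$. The number $d(w_i,A)$ equals the length of the corresponding step, except at the last step, where it exceeds that length by at most $d(z',A)$. Summing gives the first inequality. The second follows from the first, since a geodesic satisfies $|p|\leq d(z,A)+d(Pz,Pz')+d(z',A)$.
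\end{proof}

We also record a standard fact about projections in hyperbolic graphs.

\begin{lemma}\label{hyp proj}
Let $q\colon I\to\mathcal{Y}$ be a $(K,K)$-quasi-geodesic in a $\delta$-hyperbolic graph, where $I$ is an interval of integers. For each vertex $a$, let $\Pi a\in I$ be the parameter of a nearest point of $q$. There is an integer $c=c(K,\delta)\geq1$ such that:
\begin{enumerate}
\item if $d(a,b)\leq2$, then $|\Pi a-\Pi b|\leq c$;
\item if $|\Pi a-\Pi b|>c$, then every geodesic from $a$ to $b$ passes within $c$ of both $q(\Pi a)$ and $q(\Pi b)$.
\end{enumerate}
\end{lemma}

\subsection{Spheres}

Until Section \ref{sec mltg} we fix $n\geq3$ and write $F=F_n$ and $G=\Out(F)$. All constants may depend on $n$.

Two $F$-trees are \emph{compatible} if some $F$-tree has equivariant alignment-preserving maps onto both. One-edge free splittings of $F$ correspond to isotopy classes of essential spheres in $\#_nS^1\times S^2$, and compatibility corresponds to disjointness. We call one-edge free splittings \emph{spheres}. A \emph{system} is a nonempty set of pairwise compatible spheres. It has at most $3n-3$ members and is dual to a free splitting. It is \emph{complete} if $F$ acts freely on the dual tree.

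Each lift of a sphere to the universal cover divides the space of ends $\partial F$ into two nonempty clopen sets, which we call \emph{half-spaces} of the sphere. Write $\hh^*=\partial F\setminus\hh$. Two subsets $\hh,\kk$ \emph{cross} if $\hh\cap\kk$, $\hh\cap\kk^*$, $\hh^*\cap\kk$, $\hh^*\cap\kk^*$ are all nonempty, and are \emph{nested} otherwise. We use the following standard facts; see \cite{Hat95,CQR17}.
\begin{itemize}
\item A nonempty proper clopen set is a half-space of a sphere exactly when it is nested with all its $F$-translates. The half-spaces of that sphere are then its translates and their complements.
\item Two spheres are compatible exactly when their half-spaces are pairwise nested. A given half-space crosses only finitely many half-spaces of a given sphere.
\item No nontrivial element of $F$ preserves a half-space.
\item A system is complete exactly when the two fixed points in $\partial F$ of each nontrivial element are separated by one of its half-spaces.
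\end{itemize}

\begin{definition}
Let $X$ be the graph whose vertices are the complete systems, two of them being adjacent if their union is a system. We write $d$ for its metric.
\end{definition}

The graph $X$ is the $1$-skeleton of the spine of Outer space \cite{CV86,Hat95} with some edges added. It is connected and locally finite, and $G$ acts on it with finite stabilizers and finite quotient. So $X$ is quasi-isometric to $G$, and we work in $X$ throughout.

\subsection{Splitting Graphs}

The \emph{sphere graph} $\cS$ has the spheres as vertices. The graph $\cZ$ has as vertices the one-edge splittings of $F$ whose edge group is trivial or maximal cyclic. In both graphs, edges join compatible splittings, so $\cS\subset\cZ$. Handel and Mosher \cite{HM13a} proved that $\cS$ is hyperbolic. Horbez \cite{Hor16}, following Mann \cite{Man14}, proved that $\cZ$ is hyperbolic.

For each $x\in X$ choose a sphere $\pi x\in x$. The map $\pi$ is $1$-Lipschitz to both $\cS$ and $\cZ$. It is equivariant up to an error of one, which we absorb into constants when we translate by $G$.

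The next lemma expresses the sense in which $\cZ$ is obtained from $\cS$ by coning off the fixed sets of Dehn twists.

\begin{lemma}\label{twists}
Any two adjacent vertices of $\cZ$ are compatible with a common sphere. If a vertex $Y$ of $\cZ$ is not a sphere, then some element of $G$ of infinite order fixes every sphere compatible with $Y$.
\end{lemma}

\begin{proof}
The first claim is clear if one of the vertices is a sphere. Otherwise their common refinement has infinite cyclic edge groups. As $F$ is not one-ended, some vertex group splits freely relative to its incident edge groups \cite[Theorem 18]{Wil12}. Blowing up that vertex produces the required sphere.

For the second claim, take the Dehn twist about the edge of $Y$. The vertex groups of $Y$ are nonabelian, because the edge group is maximal cyclic, so the twist has infinite order. If $\sigma$ is compatible with $Y$, the twist is also a twist about an edge of their common refinement. It therefore preserves that refinement, and so fixes $\sigma$.
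\end{proof}

Let $\overline{CV}$ be the compact space of projective classes of very small $F$-trees. It contains the vertices of $\cZ$, and also the vertices of $X$, viewed as trees with unit edges. Compatibility is a closed relation on $\overline{CV}$ \cite[Corollary A.12]{GL17}. We need the following part of Horbez's description of $\partial\cZ$. It is the $\cZ^{max}$ version of the main theorem of \cite{Hor16} and of the results accompanying it, all summarized in the introduction there.

\begin{thm}[\cite{Hor16}]\label{horbez}
There is a subset of $\overline{CV}$, whose members are called \emph{averse} trees, and a map $\partial\pi$ from it to $\partial\cZ$ with the following properties.
\begin{enumerate}
\item A tree in $\overline{CV}$ that is compatible with an averse tree is averse, and the two have the same image under $\partial\pi$.
\item If $x_i\in X$ converge to an averse tree $T$, then $\pi x_i\to\partial\pi(T)$.
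\item If $x_i\in X$ converge to a tree that is not averse, then $\pi x_i$ does not converge to a point of $\partial\cZ$.
\end{enumerate}
\end{thm}

\section{Surgery and Product Regions}\label{sec surgery}

This section supplies the tools that replace a hierarchy structure. Morse subsets play no role in it.

\subsection{Simultaneous Surgery}

We describe surgery in terms of half-spaces, so that it applies to any finite set of spheres at once. This is a version of the combings in \cite{HV96} and \cite[Section 4]{HiHo17}.

\begin{definition}
Let $\Sigma$ be a system and $\cW$ a finite set of spheres, not all compatible with $\Sigma$. Choose a half-space $\ee$ of $\Sigma$ that crosses some half-space of $\cW$. Among the finitely many half-spaces of $\cW$ crossing $\ee$, choose one, $\hh$, that is minimal under inclusion. Let $\omega\in\cW$ be its sphere. The \emph{children} of $\omega$ are the spheres determined by the two \emph{corners} $\hh\cap\ee$ and $\hh\cap\ee^*$. Every other sphere of $\cW$ is its own child.

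Replacing $\cW$ by the set of children is a \emph{surgery step toward $\Sigma$}. We repeat it until all spheres are compatible with $\Sigma$. For a sphere or set of spheres $S$ in $\cW$, write $S^k$ for its set of descendants after $k$ steps.
\end{definition}

Spheres compatible with $\Sigma$ never change. The next lemma shows that the definition makes sense and lists its properties.

\begin{lemma}\label{surgery}
The corners are half-spaces of spheres, and the process terminates. Moreover:
\begin{enumerate}
\item If $S\subset\cW$ is a system, then so is $S^k\cup S^{k+1}$. If $S$ is complete, then so is $S^k$.
\item Let $\kk$ be a half-space of $\sigma\in\cW$. Let $\mathcal{B}(\kk,\Sigma)$ be the finite Boolean algebra generated by $\kk$ and the half-spaces of $\Sigma$ that cross $\kk$. Every sphere of $\sigma^k$ has a half-space in $\mathcal{B}(\kk,\Sigma)$, and $\kk$ is a Boolean combination of half-spaces of $\sigma^k$ that lie in $\mathcal{B}(\kk,\Sigma)$.
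\item If a subgroup of $G$ has finite orbits on $\sigma$ and on each sphere of $\Sigma$, then it has a finite orbit on each descendant of $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider one step. If $\kk\subsetneq\hh$ is a half-space of $\cW$, then $\kk$ does not cross $\ee$, while $\kk^*\supset\hh^*$ meets both $\ee$ and $\ee^*$. Hence
\begin{equation}\label{inside corner}
\text{every half-space $\kk\subsetneq\hh$ of $\cW$ lies in one corner of $\hh$.}
\end{equation}
It follows that each half-space of $\cW$ nested with $\hh$ is nested with both corners.

Next we compare the corners of $\hh$ with those of $g\hh$, for $1\neq g\in F$. If $\hh$ and $g\hh$ are disjoint, or one contains the other, the corners are nested by \eqref{inside corner}. In the remaining case $g\hh^*\subsetneq\hh$ and $\hh^*\subsetneq g\hh$. By \eqref{inside corner} there are $\ee_1\in\{\ee,\ee^*\}$ containing $g\hh^*$ and $\ee_2\in\{g\ee,g\ee^*\}$ containing $\hh^*$. Then $\ee_2$ meets both $\ee_1$ and $\ee_1^*$, and $\ee_1$ meets $\ee_2^*$. Since $\ee_1$ and $\ee_2$ are nested, $\ee_1^*\cap\ee_2^*=\emptyset$. So $\hh^*\cup\ee_1^*$ and $g\hh^*\cup\ee_2^*$ are disjoint. Each corner of $\hh$, or its complement, lies in the first set. Each corner of $g\hh$, or its complement, lies in the second. The corners are therefore nested.

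This shows that the corners are half-spaces and proves the first claim in (1). If $\hh$ separates two points of $\partial F$, then so does one of its corners, which proves the second.

Any half-space of $\Sigma$ other than $\ee,\ee^*$ lies, up to complementation, inside $\ee$ or inside $\ee^*$. So it crosses at most one corner, and if it does then it crosses $\hh$. As $\ee$ crosses neither corner, the total number of $F$-orbits of crossing pairs drops at each step, and the process terminates. The same observation, with the fact that $\hh$ is the union of its corners, proves (2) by induction on $k$. By (2), the descendants of $\sigma$ lie in a finite set that depends only on $\sigma$ and $\Sigma$, and this gives (3).
\end{proof}

By (1), if $x_0,\dots,x_N$ is a path in $X$ whose spheres belong to $\cW$, then consecutive terms of $x_0^k,\dots,x_N^k$ are equal or adjacent, and $d(x_i^k,x_i^{k+1})\leq1$. Likewise, choosing any sphere from each $\sigma_i^k$ turns a path $\sigma_0,\dots,\sigma_D$ in $\cS$ into a path of no greater length.

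When a system $S\subset\cW$ is in normal form with respect to $\Sigma$, the circles of intersection correspond to the orbits of crossing pairs \cite{Hat95,CQR17}. The minimality of $\hh$ says that the disc of $\Sigma$ on the side of $\hh$ is innermost, and the corners are bounded by the two surgered spheres. Thus $(S^k)$ is a generalized surgery path in the sense of Hilion and Horbez, and their results apply.

\begin{thm}[{\cite[Theorem 1.2 and Proposition 6.2]{HiHo17}}]\label{hilion horbez}
There are constants $Q$ and $\Delta$ such that the following hold for every surgery toward a system $\Sigma$.
\begin{enumerate}
\item Let $S\subset\cW$ be a system, and let $\eta$ be a vertex on a geodesic of $\cS$ from a sphere of $S$ to a sphere of $\Sigma$. Then for some $k$, every sphere of $S^k$ is within $Q$ of $\eta$.
\item If $\sigma,\sigma'\in\cW$ are compatible and $\sigma^k\cap(\sigma')^k=\emptyset$, then every sphere of $\sigma^k$ is within $\Delta$ of $\sigma$ in $\cS$.
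\end{enumerate}
\end{thm}

We draw one consequence from each part.

\begin{lemma}\label{short witnesses}
Let $x,y\in X$, and let $\eta$ be a vertex on a geodesic of $\cS$ from $\pi x$ to $\pi y$. There is $z\in X$ with $d(x,z)\leq d(x,y)$ and $d_\cS(\pi z,\eta)\leq Q$.
\end{lemma}

\begin{proof}
Surger a geodesic of $X$ from $x$ to $y$ toward $x$. Since $x^k=x$, we have $d(x,y^k)\leq d(x,y)$ for all $k$. Apply Theorem \ref{hilion horbez}(1) to $S=y$.
\end{proof}

\begin{lemma}\label{common}
Let $\sigma_0,\dots,\sigma_D$ be a path in $\cS$ contained in $\cW$. If $\sigma_0^k\cap\sigma_D^k=\emptyset$, then every sphere of $\sigma_0^k$ is within $D(\Delta+2)$ of $\sigma_0$.
\end{lemma}

\begin{proof}
We induct on $D$. If $\sigma_0^k\cap\sigma_1^k=\emptyset$, which covers the case $D=1$, apply Theorem \ref{hilion horbez}(2). Otherwise let $j\leq k$ be the first time at which $\sigma_0^j$ and $\sigma_1^j$ share a sphere $\eta_1$. Then $d_\cS(\sigma_0,\eta_1)\leq\Delta+1$. Choose $\eta_i\in\sigma_i^j$ for $i\geq2$, and apply the inductive hypothesis to the path $\eta_1,\dots,\eta_D$ and the steps after time $j$. The descendants of $\eta_1$ at time $k$ are within $(D-1)(\Delta+2)$ of $\eta_1$, and the other spheres of $\sigma_0^k$ are adjacent to them.
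\end{proof}

\subsection{Product Regions}

Two kinds of sets will play the part of product regions, one in $X$ and one in $\cS$.

\begin{definition}
For a sphere $\sigma$, let $X_\sigma\subset X$ be the set of complete systems compatible with $\sigma$. For $\tau\in G$, let $\Per(\tau)\subset\cS$ be the set of spheres with finite $\langle\tau\rangle$-orbit.
\end{definition}

Part (1) of the next lemma is a form of the undistortion theorem in \cite{HM13b}.

\begin{lemma}\label{regions}
\begin{enumerate}
\item Any two points of $X_\sigma$ are joined by a geodesic of $X$ that lies in $X_\sigma$.
\item If $\sigma$ and $\sigma'$ are adjacent in $\cS$, then $X_\sigma\cap X_{\sigma'}$ is unbounded.
\item Every geodesic of $\cS$ with endpoints in $\Per(\tau)$ lies within $Q$ of $\Per(\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), surger any geodesic between the two points toward $\sigma$. For (3), surger one endpoint toward the other, and use Lemma \ref{surgery}(3) and Theorem \ref{hilion horbez}(1).

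For (2), consider the two-edge splitting dual to $\{\sigma,\sigma'\}$. We claim that it has a vertex whose group is nonabelian, or is nontrivial with valence at least two. If there is one vertex, its group has rank $n-2\geq1$. If there are two, their ranks sum to $n-1\geq2$ and at most one has valence one. If there are three, the middle one has nontrivial group since $\sigma\neq\sigma'$. This proves the claim, so the group of twists of the splitting is infinite \cite[Proposition 3.1]{Lev05}. That group preserves the nonempty set $X_\sigma\cap X_{\sigma'}$.
\end{proof}

The product structure of $X_\sigma$ comes from two commuting free groups $U_\sigma,V_\sigma\leq G$ of rank at least two.
\begin{itemize}
\item If $\sigma$ is nonseparating, write $F=F'\ast\langle t\rangle$ with $F'$ the vertex group. The two groups consist of the automorphisms that fix $F'$ and send $t\mapsto at$, respectively $t\mapsto ta$, for $a\in F'$.
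\item If $\sigma$ is the splitting $F'\ast F''$ with both factors nonabelian, each group conjugates one factor by its own elements and fixes the other factor.
\item If $\sigma$ is $F'\ast\mathbb{Z}$, use the groups of the nonseparating sphere with vertex group $F'$.
\end{itemize}
The unordered pair $\{U_\sigma,V_\sigma\}$ depends equivariantly on $\sigma$, and there are finitely many $G$-orbits of pairs $(\sigma,x)$ with $x\in X_\sigma$. So there is $C_0\geq1$ such that, for each such pair, both $U_\sigma$ and $V_\sigma$ contain two elements that generate a free group of rank two and move $x$ by at most $C_0$. This lets us route a path around any ball.

\begin{lemma}\label{detour}
There is $\kappa\in(0,1/2)$ such that for every $C$ and all sufficiently large $R$ the following holds. Let $x,y\in X_\sigma$ and $o\in X$ satisfy $d(x,y)\leq CR$ and $d(o,x),d(o,y)\geq R$. Then some path from $x$ to $y$ of length at most $(3C+2)R$ avoids $\cN_{\kappa R}(o)$.
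\end{lemma}

\begin{proof}
Let $k=\lfloor R/2C_0\rfloor$. Choose $3^k$ elements $u\in U_\sigma$ that move $x$ by at most $R/2$, and $3^k$ elements $v\in V_\sigma$ that move $y$ by at most $R/2$. Take geodesics $\gamma$ from $x$ to $y$, $\alpha_u$ from $x$ to $ux$, and $\beta_v$ from $y$ to $vy$. Since $uv=vu$, the paths
$$\alpha_u,\quad u\gamma,\quad u\beta_v,\quad uv\gamma,\quad v\alpha_u,\quad v\gamma,\quad\beta_v,$$
suitably oriented, join the points $x,\ ux,\ uy,\ uvy,\ uvx,\ vx,\ vy,\ y$ in order. Their total length is at most $(3C+2)R$, and $\alpha_u,\beta_v$ stay at distance at least $R/2$ from $o$.

There is $b>1$ such that for all $w\in X$ and $s\geq0$, at most $b^{s+1}$ elements of $G$ send $w$ into $\cN_s(o)$. Choose $\kappa<1/2$ with $b^\kappa<3^{1/2C_0}$, and put $m=(2CR+R+3)b^{\kappa R+1}$. For each $v$, at most $m$ choices of $u$ make $u(\gamma\cup\beta_v\cup v\gamma)$ meet $\cN_{\kappa R}(o)$. For each $u$, at most $m$ choices of $v$ make $v(\alpha_u\cup\gamma)$ meet it. When $R$ is large we have $2m<3^k$, so some pair $(u,v)$ avoids both events.
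\end{proof}

\subsection{A Chain Condition}

The last tool lets us pass from finite to infinite families of spheres. Guirardel and Horbez \cite{GH21} established a chain condition for stabilizers of families of free splittings. We give a direct proof of the weak form that we need.

\begin{prop}\label{chain}
Let $\sigma_1,\sigma_2,\dots$ be spheres such that each $G_j=\bigcap_{i\leq j}\Stab(\sigma_i)$ is infinite. Then $\bigcap_jG_j$ is infinite.
\end{prop}

\begin{proof}
Call a sphere \emph{periodic} if it has finite $G_j$-orbit for some $j$. Let $\Sigma$ be maximal among systems of periodic spheres. Fix a half-space $\kk_i$ of $\sigma_i$, and let $\mathcal{E}_i$ be the finite set of half-spaces of $\Sigma$ that lie in $\mathcal{B}(\kk_i,\Sigma)$. Surger $\sigma_i$ toward $\Sigma$. Its final descendants are periodic by Lemma \ref{surgery}(3) and are compatible with $\Sigma$, so they belong to $\Sigma$. By Lemma \ref{surgery}(2), $\kk_i$ is a Boolean combination of members of $\mathcal{E}_i$.

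Choose one half-space from each sphere of $\Sigma$, and call these $\ee_1,\dots,\ee_p$. Let $H_0\leq G$ consist of the classes that have, for each $a$, a representative $\Psi_a\in\operatorname{Aut}(F)$ preserving $\ee_a$. This representative is unique, and $H_0$ has finite index in $\Stab(\Sigma)$. Let $H_j\leq H_0$ consist of the classes that have, for each $i\leq j$, a representative preserving every member of $\mathcal{E}_i$. Then $H_j\leq G_j$. An automorphism that preserves $\Sigma$ and $\kk_i$ permutes $\mathcal{E}_i$, so $H_j$ has finite index in $\Stab(\Sigma)\cap G_j$. That group contains a finite index subgroup of some $G_{j'}$, so $H_j$ is infinite.

Let $f_1,\dots,f_n$ be a basis of $F$. The representative preserving $g\ee_a$, or equivalently $g\ee_a^*$, is $f\mapsto g\Psi_a(g^{-1}fg)g^{-1}$. So $H_j$ is cut out of $H_0$ by conditions of the form
$$g\,\Psi_a(g^{-1}f_lg)\,g^{-1}=h\,\Psi_b(h^{-1}f_lh)\,h^{-1}.$$
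These are equations over $F$ in the $pn$ unknowns $\Psi_a(f_l)$. Every system of equations over $F$ in finitely many unknowns is equivalent to a finite subsystem \cite{Gub86}. Hence the chain $(H_j)$ is eventually constant, and its intersection is infinite.
\end{proof}

\section{Morse Subsets and the Top Level Space}\label{sec forward}

The goal of this section is Theorem \ref{embeds}, which says that a Morse subset of $X$ is coarsely dense or embeds in $\cZ$. We fix a gauge $M$ and put $\mu=M(1,0)$. Constants may depend on $M$, but never on the particular subset.

\subsection{Dense or Thin}

We first show that a Morse subset with a large overlap with one product region must coarsely contain all of them.

\begin{prop}\label{dense or thin}
There are a constant $\rho$ and a function $L$ such that every $M$-Morse subset $A\subset X$ satisfies $\cN_\rho(A)=X$ or
\begin{equation}\label{thin}
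\diam\big(X_\sigma\cap\cN_r(A)\big)\leq L(r)\qquad\text{for all spheres $\sigma$ and all $r$.}
\end{equation}
\end{prop}

\begin{proof}
Let $r_0=r(M,\kappa/100)$. Choose an integer $\rho\geq2r_0/\kappa$ large enough for Lemma \ref{detour} to hold with $C=14$ and $R=\rho$. Put $L(r)=8\max(r,r_0)+12\rho$. We claim that if \eqref{thin} fails for $\sigma$ and $r$, then $X_\sigma\subset\cN_\rho(A)$. We may assume $r\geq r_0$.

Let $B=X_\sigma\cap\cN_{r_0}(A)$. On a geodesic with endpoints in $\cN_r(A)$, each maximal subpath at distance at least $r_0$ from $A$ has length at most $4r$, by Lemma \ref{far paths}. With Lemma \ref{regions}(1), this shows that $\diam B>12\rho$. The same fact with $r=r_0$ shows that any two points of $B$ are joined by a sequence in $B$ with steps of length at most $4r_0$.

If the claim fails, then since $X_\sigma$ is connected there is $x\in X_\sigma$ with $d(x,A)=\rho$. Follow a geodesic in $X_\sigma$ from $x$ to $B$, and let $y_0$ be its first vertex in $B$. Lemma \ref{far paths} gives $d(x,y_0)\leq4\rho$. By the previous paragraph there is $y\in B$ with $6\rho\leq d(y_0,y)\leq10\rho$. Then $d(x,y)\leq14\rho$, and both $x$ and $y$ are at distance at least $\rho$ from $Px$. Lemma \ref{detour} gives a path from $x$ to $y$ of length at most $44\rho$ that avoids $\cN_{\kappa\rho}(Px)$. But by Lemma \ref{far paths}, its first vertex $w$ in $\cN_{r_0}(A)$ satisfies
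$$d(w,Px)\leq r_0+\tfrac{\kappa}{100}(44\rho+\rho+r_0)<\kappa\rho.$$
This contradiction proves the claim.

If $X_\sigma\subset\cN_\rho(A)$, then \eqref{thin} fails for every sphere adjacent to $\sigma$, by Lemma \ref{regions}(2). Since $\cS$ is connected and the sets $X_\sigma$ cover $X$, a single failure of \eqref{thin} forces $\cN_\rho(A)=X$.
\end{proof}

Call an $M$-Morse subset \emph{thin} if it satisfies \eqref{thin}. For the rest of this section, $A$ is thin.

\subsection{Small Projections}

Next we show that points which are close in $\cS$ have nearby projections to $A$, up to a sublinear error. Write $z\approx_mz'$ if $z\in X_\sigma$ and $z'\in X_{\sigma'}$ for some spheres with $d_\cS(\sigma,\sigma')\leq m$.

\begin{prop}\label{small}
For every $m\geq0$ and $\eps>0$ there is $E=E(m,\eps)$ such that
$$z\approx_mz'\quad\Longrightarrow\quad d(Pz,Pz')\leq\eps\,\ell(z,z')+E.$$
\end{prop}

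The proof is by induction on $m$, and the following lemma drives it. Note that the lemma places no bound on the number of steps $k_0$.

\begin{lemma}\label{tether}
Suppose Proposition \ref{small} holds for $m$. For each $\eps\in(0,1]$ there is $N_0=N_0(m,\eps)$ with the following property. Let $z_k,z_k'\in X$ for $0\leq k\leq k_0$, and put $\ell=\ell(z_0,z_0')$. Assume that
\begin{enumerate}
\item $d(z_k,z_{k+1})\leq1$ for $k<k_0$, and $d(z_k,z_k')\leq d(z_0,z_0')$ for all $k$;
\item $z_k\approx_mz_0$ and $z_k'\approx_mz_0'$ for all $k$;
\item $\ell\geq N_0$ and $d(Pz_0,Pz_0')\geq\eps\ell$.
\end{enumerate}
Then for all $k$,
$$d(z_k,z_0)\leq4\ell,\qquad\ell(z_k,z_k')\leq15\ell,\qquad d(Pz_k,Pz_k')\geq\eps\ell/2.$$
\end{lemma}

\begin{proof}
Put $\eps'=\eps/100$ and $r=r(M,\eps')$. Choose $N_0$ with $\eps'N_0\geq\max(r,E(m,\eps'))$. It suffices to derive the three conclusions for a given $k$ from the weaker bound $d(z_k,z_0)\leq5\ell$. Indeed, that bound holds for $k=0$, and the first conclusion for $k$ implies it for $k+1$.

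The weaker bound gives $d(z_k,A)\leq6\ell$, $d(z_k',A)\leq7\ell$, and $d(z_k',z_0')\leq7\ell$. So $\ell(z_0,z_k)$, $\ell(z_0',z_k')$, and $\ell(z_k,z_k')$ are all at most $15\ell$. By (2) and Proposition \ref{small}, both $d(Pz_0,Pz_k)$ and $d(Pz_0',Pz_k')$ are at most $16\eps'\ell$. Hence
$$d(Pz_k,Pz_k')\geq\eps\ell-32\eps'\ell\geq\eps\ell/2>\eps'\ell(z_k,z_k').$$
By Lemma \ref{far paths}, a geodesic from $z_k$ to $z_k'$ meets $\cN_r(A)$. Therefore $d(z_k,A)\leq\ell+r\leq2\ell$, and
$$d(z_k,z_0)\leq d(z_k,A)+d(Pz_k,Pz_0)+d(z_0,A)\leq4\ell.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
We may assume $\eps\leq1$. Let $m=0$, so that $z$ and $z'$ are joined by a geodesic in some $X_\sigma$. Put $r=r(M,\eps)$. If the geodesic misses $\cN_r(A)$, apply Lemma \ref{far paths}. Otherwise, let $w$ and $w'$ be its first and last vertices in $\cN_r(A)$. Thinness gives $d(Pw,Pw')\leq L(r)+2r$. Applying Lemma \ref{far paths} to the initial and terminal segments, when they are nontrivial, we obtain
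$$d(Pz,Pz')\leq\eps\,\ell(z,z')+L(r)+4r.$$

Now assume the proposition for $m$, and let $z\approx_{m+1}z'$. Take a path $\sigma_0,\dots,\sigma_{m+1}$ in $\cS$, possibly with repetitions, such that $z\in X_{\sigma_0}$ and $z'\in X_{\sigma_{m+1}}$. Let $j=\lfloor(m+1)/2\rfloor$. Surger this path, together with a geodesic of $X$ from $z$ to $z'$, toward $\sigma_j$. Put $z_k=z^k$ and $z_k'=(z')^k$, and let $k_0$ be the final time. Condition (1) of Lemma \ref{tether} holds by Lemma \ref{surgery}.

To check condition (2), note that $\sigma_j$ and its neighbors on the path never change. If $j\leq1$, then $\sigma_0$ never changes. Otherwise each sphere of $\sigma_0^k$ is within $j-1$ of $\sigma_{j-1}$, and so within $2(j-1)\leq m$ of $\sigma_0$. Similarly, each sphere of $\sigma_{m+1}^k$ is within $2(m-j)\leq m$ of $\sigma_{m+1}$. These spheres are compatible with $z_k$ and $z_k'$ respectively, so (2) holds.

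Let $\ell=\ell(z,z')$, $E_0=E(0,\eps/60)$, and $E=\max(N_0(m,\eps),4E_0/\eps)$. Suppose that $d(Pz,Pz')>\eps\ell+E$. Then $\ell>E$, and condition (3) holds. Both $z_{k_0}$ and $z_{k_0}'$ lie in $X_{\sigma_j}$, so Lemma \ref{tether} and the case $m=0$ give
$$\eps\ell/2\leq d(Pz_{k_0},Pz_{k_0}')\leq\tfrac{\eps}{60}\cdot15\ell+E_0.$$
Thus $\ell\leq4E_0/\eps\leq E$, a contradiction.
\end{proof}

\subsection{Progress in the Sphere Graph}

We now add up the sublinear errors along a geodesic of $\cS$. Lemma \ref{short witnesses} lets us choose the intermediate points so that the total error is only a fraction of the distance.

\begin{prop}\label{sphere progress}
There is $K_1$ such that for every geodesic $\gamma$ contained in $\cN_\mu(A)$, the path $\pi\circ\gamma$ is a $(K_1,K_1)$-quasi-geodesic in $\cS$.
\end{prop}

\begin{proof}
Since $\pi$ is Lipschitz, it suffices to bound $N=d(a,b)$ linearly in terms of $m=d_\cS(\pi a,\pi b)$ for $a,b\in A$. Let $\gamma\colon[0,N]\to X$ be a geodesic from $a$ to $b$. It lies in $\cN_\mu(A)$. Let $q\colon[0,m]\to\cS$ be a geodesic from $\pi a$ to $\pi b$, with $\Pi$ and $c$ as in Lemma \ref{hyp proj}. Put $f(t)=\Pi(\pi\gamma(t))$ and $j=\max(1,\lfloor m/3c\rfloor)$.

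For $0\leq i<j$, let $t_i$ be the first time at which $f\geq3ci$, so that $3ci\leq f(t_i)\leq3ci+c$. Put $t_j=t_{j+1}=N$ and $s_i=t_{i+1}-t_i$. For $0<i<j$ we have $f(t_{i+1})-f(t_i)>c$, so a geodesic of $\cS$ from $\pi\gamma(t_i)$ to $\pi\gamma(t_{i+1})$ passes within $c$ of $q(f(t_i))$. Lemma \ref{short witnesses} then provides $z_i\in X$ with
$$d(z_i,\gamma(t_i))\leq s_i\qquad\text{and}\qquad d_\cS\big(\pi z_i,q(f(t_i))\big)\leq c+Q.$$
The points $z_0=a$ and $z_j=b$ satisfy the same bounds.

As $f(t_{i+1})-f(t_i)\leq6c$, we have $z_i\approx_{m_0}z_{i+1}$ for $m_0=8c+2Q$. Also $\ell(z_i,z_{i+1})\leq3s_i+2s_{i+1}+2\mu$. With $E=E(m_0,1/10)$, Proposition \ref{small} gives
$$N\leq\sum_{i<j}d(Pz_i,Pz_{i+1})\leq\tfrac1{10}\cdot5N+j(E+\mu).$$
So $N\leq2(E+\mu)(m+1)$.
\end{proof}

\subsection{Progress in the Cyclic Splitting Graph}

It remains to show that $\pi(A)$ cannot run alongside $\Per(\tau)$ for long when $\tau$ has infinite order. The first step converts closeness in $\cS$ into closeness in $X$.

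\begin{lemma}\label{exact}
For every $D$ there are $L_0$ and $R$ with the following property. Let $z,z'\in\cN_\mu(A)$ satisfy $d(z,z')=L_0$, and suppose that $\pi z$ and $\pi z'$ are within $D$ of $\Per(\tau)$ in $\cS$. Then some $w\in X$ with $d(w,z')\leq R$ contains a sphere of $\Per(\tau)$.
\end{lemma}

\begin{proof}
Put $\Delta'=D(\Delta+2)$ and $m=\max(2D,\Delta'+1)$. Choose an integer $L_0\geq\max(6\mu,N_0(m,1/2))$ so large that $d_\cS(\pi z,\pi z')>D+\Delta'+1$. This is possible by Proposition \ref{sphere progress}. Let $\eta,\eta'\in\Per(\tau)$ be within $D$ of $\pi z,\pi z'$ respectively. Surger three geodesics simultaneously toward $\eta$: one in $X$ from $z$ to $z'$, one in $\cS$ from $\pi z$ to $\eta$, and one in $\cS$ from $\pi z'$ to $\eta'$.

The descendants of $\pi z$ stay within $D$ of $\eta$, and so within $2D$ of $\pi z$. The final descendants of $\pi z'$ are compatible with $\eta$, so they are more than $\Delta'$ from $\pi z'$. By Lemma \ref{common}, there is a first time $k_0$ at which $(\pi z')^{k_0}$ and $(\eta')^{k_0}$ share a sphere, and up to that time the descendants of $\pi z'$ stay within $\Delta'+1$ of $\pi z'$. The shared sphere belongs to $w=(z')^{k_0}$, and it lies in $\Per(\tau)$ by Lemma \ref{surgery}(3).

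Let $\ell=\ell(z,z')$, so that $L_0\leq\ell\leq L_0+2\mu$ and $d(Pz,Pz')\geq L_0-2\mu\geq\ell/2$. Lemma \ref{tether} applies to $z^k$ and $(z')^k$ for $k\leq k_0$, and gives $d(z^{k_0},z)\leq4\ell$. Hence $d(w,z')\leq6\ell\leq6(L_0+2\mu)$.
\end{proof}

The chain condition now rules out long overlaps.

\begin{prop}\label{no twists}
For every $D$ there is $L_1$ with the following property. Let $\tau\in G$ have infinite order, and let $\gamma$ be a geodesic in $\cN_\mu(A)$ whose endpoints are sent by $\pi$ to within $D$ of $\Per(\tau)$ in $\cS$. Then $|\gamma|\leq L_1$.
\end{prop}

\begin{proof}
Suppose there are counterexamples $(A_i,\gamma_i,\tau_i)$ with $|\gamma_i|\to\infty$. By Proposition \ref{sphere progress}, Lemma \ref{regions}(3), and the hyperbolicity of $\cS$, all of $\pi\circ\gamma_i$ lies uniformly close to $\Per(\tau_i)$. So by Lemma \ref{exact}, there are $L_0$ and $R$ such that every vertex of $\gamma_i$ after the first $L_0$ is within $R$ of a complete system containing a sphere of $\Per(\tau_i)$.

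Translate so that the midpoints of the $\gamma_i$ lie in a fixed finite set. Since $X$ is locally finite, we may pass to a subsequence along which all these data are eventually constant on each ball. Being $M$-Morse and satisfying \eqref{thin} both pass to the limit. We obtain a thin set $A$, a geodesic $\gamma\colon\mathbb{Z}\to\cN_\mu(A)$, and for each $t$ a sphere $\sigma_t$ in a complete system $w_t$ with $d(w_t,\gamma(t))\leq R$. Any finitely many of the $\sigma_t$ lie in a common $\Per(\tau_i)$, so they are fixed by a power of $\tau_i$. By Proposition \ref{chain}, the group $H=\bigcap_t\Stab(\sigma_t)$ is infinite.

Let $h\in H$ and $d_h=d(\gamma(0),h\gamma(0))$. Since $h$ fixes $\sigma_t$, we have $\gamma(t)\approx_{2R+2}h\gamma(t)$ for all $t$. Also $d(\gamma(t),h\gamma(t))\leq2|t|+d_h$. By Proposition \ref{small} with $\eps=1/100$,
$$d\big(P(h\gamma(t)),\gamma(t)\big)\leq|t|/10$$
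once $|t|$ is large in terms of $h$. So for large $N$, the points $z=h\gamma(N)$ and $z'=h\gamma(2N)$ satisfy $d(Pz,Pz')\geq N/2$ and $\ell(z,z')\leq8N$. By Lemma \ref{far paths}, the geodesic $h\gamma[N,2N]$ meets $\cN_r(A)$, where $r=r(M,1/20)$ does not depend on $h$. The same holds for $h\gamma[-2N,-N]$.

Thus $h\gamma(0)$ lies on a geodesic with endpoints in $\cN_r(A)$, and the last part of Lemma \ref{far paths} places it in $\cN_{3r}(A)$. It follows that
$$Hw_0\subset X_{\sigma_0}\cap\cN_{3r+R}(A).$$
This set is bounded because $A$ is thin. As $G$ acts properly, $H$ is finite, a contradiction.
\end{proof}

We can now prove the main result of the section.

\begin{thm}\label{embeds}
For every gauge $M$ there are $\rho$ and $K$ such that every $M$-Morse subset $A\subset X$ satisfies $\cN_\rho(A)=X$ or
$$d(a,b)\leq K\,d_\cZ(\pi a,\pi b)+K\qquad\text{for all }a,b\in A.$$
\end{thm}

\begin{proof}
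By Proposition \ref{dense or thin} we may assume that $A$ is thin. Let $\gamma$ be a geodesic from $a$ to $b$. By Proposition \ref{sphere progress}, $\pi\circ\gamma$ is a $(K_1,K_1)$-quasi-geodesic in $\cS$. Let $\Pi$ and $c$ be given for it by Lemma \ref{hyp proj}, and let $L_1$ be given by Proposition \ref{no twists} for $D=c+Q$.

We claim that $|\Pi\sigma-\Pi\sigma'|\leq\max(c,L_1)$ whenever $\sigma$ and $\sigma'$ are compatible with a common vertex $Y$ of $\cZ$. If $Y$ is a sphere, this is Lemma \ref{hyp proj}(1). Otherwise Lemma \ref{twists} gives $\tau$ of infinite order with $\sigma,\sigma'\in\Per(\tau)$. If $|\Pi\sigma-\Pi\sigma'|>c$, then Lemmas \ref{hyp proj}(2) and \ref{regions}(3) show that $\pi\gamma(\Pi\sigma)$ and $\pi\gamma(\Pi\sigma')$ are within $c+Q$ of $\Per(\tau)$. Proposition \ref{no twists} then proves the claim.

Let $Y_0,\dots,Y_m$ be a geodesic of $\cZ$ from $\pi a$ to $\pi b$. Put $\sigma_0=Y_0$ and $\sigma_{m+1}=Y_m$. For $1\leq i\leq m$, use Lemma \ref{twists} to choose a sphere $\sigma_i$ compatible with $Y_{i-1}$ and $Y_i$. The claim applies to each pair $\sigma_i,\sigma_{i+1}$. Since $\Pi\sigma_0$ and $\Pi\sigma_{m+1}$ are within $K_1^2$ of $0$ and $d(a,b)$ respectively,
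$$d(a,b)\leq(m+1)\max(c,L_1)+2K_1^2.\qedhere$$
\end{proof}

\section{Progress Implies the Morse Property}\label{sec converse}

This section proves the converse of Theorem \ref{embeds} for paths. Call a path $\gamma$ in $X$ \emph{$K$-progressing} if $\pi\circ\gamma$ is a $(K,K)$-quasi-geodesic in $\cZ$.

We first need a properness statement for the action on $\cZ$. Its proof adapts the limiting argument of Kobayashi and Luo, in the way that Bestvina and Fujiwara \cite{BF02} used it for curve graphs.

\begin{prop}\label{proper}
For all $K$ and $D$ there is $L_2$ with the following property. Let $x,y$ be the endpoints of a $K$-progressing path of length at least $L_2$. For each $C$, there are only finitely many pairs $z,z'\in X$ with
$$d(z,z')\leq C,\qquad d_\cZ(\pi z,\pi x)\leq D,\qquad d_\cZ(\pi z',\pi y)\leq D.$$
\end{prop}

\begin{proof}
A \emph{chain} is a finite sequence in $\overline{CV}$ whose consecutive terms are compatible. Since $\overline{CV}$ is compact and compatibility is closed, a sequence of chains of bounded length subconverges to a chain.

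We first show that if there are infinitely many pairs $(z_i,z_i')$ for some $C$, then $x$ and $y$ are joined by a chain of length at most $2D+5$. We may assume that the $z_i$ are distinct. View $z_i$ and $z_i'$ as trees with unit edges, and fix a basis of $F$. Choose $o_i\in z_i$ to minimize the largest displacement by a basis element, and call this minimum $\lambda_i$. Only finitely many vertices of $X$ have this minimum below a given bound, so $\lambda_i\to\infty$.

There are finitely many $G$-orbits of pairs at distance at most $C$. So there are $F$-equivariant quasi-isometries $\phi_i\colon z_i\to z_i'$ with constants independent of $i$. Divide both metrics by $\lambda_i$, and take ultralimits based at $o_i$ and $\phi_i(o_i)$. The additive errors vanish, so the $\phi_i$ converge to an equivariant bi-Lipschitz homeomorphism between $\mathbb{R}$-trees with no global fixed point. It restricts to a homeomorphism between their minimal subtrees $T$ and $T'$, which are the limits of $z_i$ and $z_i'$ in $\overline{CV}$ along the ultrafilter. Identify $T$ with $T'$ by this homeomorphism. The sum of the two metrics defines a common refinement, so $T$ and $T'$ are compatible.

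A path in $\cZ$ from $\pi x$ to $\pi z_i$ gives a chain of length at most $D+2$ from $x$ to $z_i$. In the limit we get such a chain from $x$ to $T$, and likewise from $T'$ to $y$. This proves the assertion.

If the proposition fails, we therefore have $K$-progressing paths of lengths tending to infinity whose endpoints $x_j,y_j$ are joined by chains of length at most $2D+5$. Translate their midpoints into a finite set, and pass to a subsequence converging to a bi-infinite path $\gamma$. Then $\pi\circ\gamma$ is a quasi-geodesic in $\cZ$, and $\pi x_j$ and $\pi y_j$ converge to its two distinct endpoints in $\partial\cZ$. After a further subsequence, $x_j\to T_-$ and $y_j\to T_+$, where $T_-$ and $T_+$ are joined by a chain. By Theorem \ref{horbez}(2) and (3), the trees $T_\pm$ are averse and the two endpoints are $\partial\pi(T_\pm)$. By Theorem \ref{horbez}(1) these are equal, a contradiction.
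\end{proof}

We now turn this into the Morse property, in the spirit of Sisto's argument for hyperbolically embedded subgroups \cite{Sis16}.

\begin{thm}\label{progress morse}
Every $K$-progressing path is Morse, with a gauge depending only on $K$.
\end{thm}

\begin{proof}
Let $\gamma$ be $K$-progressing. Take $\Pi$ and $c$ from Lemma \ref{hyp proj} for $\pi\circ\gamma$ in $\cZ$, and write $\Pi z$ for $\Pi(\pi z)$. We claim that for each integer $C\geq1$ there are integers $W$ and $r$ such that a path $p$ in $X$ meets $\cN_r(\gamma)$ whenever $\Pi$ changes by some $N\geq W$ between its endpoints and $|p|\leq CN$.

Put $b=16cC$ and $D=b+c$. Call a vertex $z$ \emph{close} if $\pi z$ is within $D$ of $\pi\circ\gamma$. By Lemma \ref{hyp proj}(2), if $z$ is not close and $d(z,z')\leq b$, then $|\Pi z-\Pi z'|\leq c$. So along a path $p'$ with no close vertices, $\Pi$ changes by at most $c(|p'|/b+1)$. Choose $W\geq\max(20c,2L_2)$, where $L_2$ is given by Proposition \ref{proper} for $K$ and $D+2$.

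Orient $p$ so that $\Pi$ increases from start to end. Cut $p$ where $\Pi$ has first increased by at least $W,2W,\dots$. This gives at least $N/2W$ subpaths with disjoint interiors, along each of which $\Pi$ increases by at least $W-c$. One of them, $p_1$, has length at most $2CW$, so that $c|p_1|/b\leq W/8$. Hence $p_1$ has close vertices. Its first and last close vertices $z,z'$ satisfy
$$\Pi z'-\Pi z\geq W-c-2(W/8+2c)\geq W/2\geq L_2.$$
Also $d(z,z')\leq2CW$ and $\Pi z'-\Pi z\leq2cCW$. The pair $x=\gamma(\Pi z)$, $y=\gamma(\Pi z')$ therefore lies in one of finitely many $G$-orbits. Proposition \ref{proper} now bounds $d(z,x)$ in terms of $K$ and $C$, which proves the claim.

Let $\alpha$ be a quasi-geodesic with endpoints on $\gamma$. After a bounded perturbation, $\alpha$ is a path each of whose subpaths has length at most $k$ times the distance between its endpoints, plus $k$. Here $k$ is an integer depending only on the constants of $\alpha$. Take $W$ and $r$ from the claim for $C=2k$. Let $p$ be a maximal subpath of $\alpha$ outside $\cN_r(\gamma)$, and let $N$ be the change in $\Pi$ between its endpoints. Each endpoint $z$ is at distance $r+1$ from some $\gamma(s)$, and then $|\Pi z-s|\leq K(2r+2+K)$. Hence $|p|\leq kN+k'$, where $k'$ depends only on $K$ and $k$. If $N\geq\max(W,k')$, then $|p|\leq CN$, contradicting the claim. So $N$ and $|p|$ are bounded, and $\alpha$ lies in a uniform neighborhood of $\gamma$.
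\end{proof}

\section{The Morse Local-to-Global Property for $\Out(F_n)$}\label{sec mltg}

It remains to assemble the results of the introduction. An orbit map $G\to X$ is a quasi-isometry, and its composition with $\pi$ is at bounded distance from an orbit map to $\cZ$. So it is enough to argue in $X$. We begin with Morse subsets.

\begin{proof}[Proof of Theorem \ref{intro dichotomy}]
Let $A$ be $M$-Morse with $\cN_\rho(A)\neq X$. By Theorem \ref{embeds}, $\pi$ restricts to a quasi-isometric embedding of $A$ in $\cZ$. A geodesic joining two points of $A$ stays within $M(1,0)$ of $A$, so it is uniformly progressing. By Theorem \ref{progress morse} it is uniformly Morse. Hence $A$ is stable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro subgroups}]
A subgroup of infinite index is not coarsely dense, so its orbit is stable by Theorem \ref{intro dichotomy}. Morse subgroups are finitely generated and undistorted \cite{Tra19}. The subgroup is therefore stable, and stable subgroups are hyperbolic.
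\end{proof}

Next we show that $\cZ$ is a Morse detectability space.

\begin{proof}[Proof of Theorem \ref{intro detect}]
Let $\gamma$ be a $(\lambda,\eps)$-quasi-geodesic in $X$, which we may take to have values in the vertex set. Suppose that $\gamma$ is $M$-Morse. Its image is not coarsely dense, since $X$ has exponential growth. By Theorem \ref{embeds}, $\pi\circ\gamma$ is a quasi-geodesic in $\cZ$, with constants depending only on $M$, $\lambda$, and $\eps$.

Conversely, suppose that $\pi\circ\gamma$ is a $(k,c)$-quasi-geodesic. Join the points of $\gamma$ at widely and evenly spaced parameters by geodesics. This gives a $K$-progressing path at bounded Hausdorff distance from $\gamma$, with both bounds depending only on $\lambda,\eps,k,c$. By Theorem \ref{progress morse}, $\gamma$ is Morse with a gauge depending only on these constants.
\end{proof}

The main theorem follows.

\begin{proof}[Proof of Theorem \ref{intro mltg}]
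For $n\geq3$, combine Theorems \ref{intro detect} and \ref{detect implies mltg}. For $n\leq2$, the group $\Out(F_n)$ is finite or virtually free. It is then hyperbolic, and hence Morse local-to-global.
\end{proof}

\end{document}
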